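\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\bE{\mathbf{E}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\p{\partial}

\begin{document}

\title{Uniqueness in law and spontaneous stochasticity for the 2D Euler equations with transport noise and white noise vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
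\maketitle

\begin{abstract}
We consider the 2D Euler equations on the torus with white noise vorticity, driven by Kraichnan transport noise of regularity $\alpha\le 1/2$ and arbitrary intensity. We prove uniqueness in law in a natural class, and show that Galerkin, point vortex and smooth-noise approximations converge to the same exponentially mixing Markov process. For $\alpha<1/2$ this process is not determined by its initial datum and the noise. For $\alpha<(3-\sqrt5)/2$, two copies which share both become independent exponentially fast.
\end{abstract}

\section{Introduction}

Flandoli, Gubinelli and Priola \cite{FGP10} showed that transport noise makes linear transport equations with H\"older drift well posed, and asked whether it can do the same for inviscid fluids. For the 2D Euler equations in vorticity form,
\begin{equation}\label{eq:SE}
\d\omega+u\cdot\nabla\omega\,\d t+\circ\d W\cdot\nabla\omega=0,\qquad u=K*\omega=\nabla^\perp\Delta^{-1}\omega,
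\end{equation}
two kinds of answers are available. The first is asymptotic. Following Galeati \cite{Gal20}, one pushes the noise to small scales, and all weak solutions, unique or not, approach the solution of the deterministic Navier--Stokes equation \cite{FGL21}. Luo, Xie and Zhao \cite{LXZ} made this quantitative on $\R^2$ for vorticity in $L^p$ with $p<2$. The second concerns a fixed noise of Kraichnan type, which is only H\"older continuous in space. After the weak uniqueness results of \cite{GL25} for regularized models, Coghi and Maurelli \cite{CM26} proved pathwise uniqueness for \eqref{eq:SE}. Their range of exponents has since been enlarged in \cite{BG26,GLP26}, and the torus is treated in \cite{LT26}. These uniqueness theorems require the vorticity to lie in some $L^p$ with $p>1$.

There is a classical class of solutions far below these spaces. Formally, \eqref{eq:SE} preserves the enstrophy measure $\mu$, under which $\omega$ is a spatial white noise and the kinetic energy is infinite. Solutions with law $\mu$ were constructed for $W=0$ by Albeverio and Cruzeiro \cite{AC90}, and from point vortices by Flandoli \cite{Fla18}. Flandoli and Luo constructed them in the presence of transport noise \cite{FL19a}, solved the associated Fokker--Planck equation \cite{FL19b}, and proved a scaling limit \cite{FL20} to the Navier--Stokes equation with space-time white noise of \cite{DPD02}. For a fixed noise, all these solutions come from compactness arguments. To our knowledge their uniqueness has remained open for every choice of $W$, both for the SPDE and for the Fokker--Planck equation.

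The purpose of this paper is to settle this question for rough noise. The answer differs from that for $L^p$ vorticity: uniqueness in law holds and pathwise uniqueness fails. We first fix the notation and the noise, and then state the results.

We work on $\T^2=\R^2/(2\pi\Z)^2$ with normalized Lebesgue measure, since on $\R^2$ the velocity of a white noise vorticity diverges at large scales. Write $\Z^2_0=\Z^2\setminus\{0\}=\Z^2_+\cup(-\Z^2_+)$, a disjoint union. Let $e_k=\sqrt2\cos(k\cdot x)$ for $k\in\Z^2_+$ and $e_k=\sqrt2\sin(k\cdot x)$ otherwise. A distribution $\omega$ of zero mean is identified with its coordinates $\omega_k=\<\omega,e_k\>$, and we set $\hat\omega_k=\<\omega,\e^{-\i k\cdot x}\>$. Under $\mu$ the $\omega_k$ are independent standard Gaussians. The projection onto the modes $0<|k|\le N$ is $\Pi_N$. All $L^2$ norms are written $\|\cdot\|$, and $(F,F')=\int FF'\,\d\mu$ is bilinear. Constants in $\lesssim$ may depend on the noise, but not on the number $n$ of variables unless we write $\lesssim_n$.

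\subsection{Structure of the noise}

The fields $\sigma_k=-|k|^{-1}\nabla^\perp e_k$ form an orthonormal basis of the divergence free fields with zero mean. They satisfy
\begin{equation}\label{eq:sigma}
K*e_k=|k|^{-1}\sigma_k,\qquad \sigma_k\cdot\nabla e_k=0,\qquad \sigma_k\cdot\nabla\sigma_k=0 .
\end{equation}
We take $W=\sum_k\theta_k\sigma_kB^k$, where $B=(B^k)_k$ is a family of independent Brownian motions.

\begin{assumption}\label{ass}
The sequence $\theta\in\ell^2(\Z^2_0)$ is radial, and there are $c_0>0$ and $\alpha\in(0,\frac12]$ such that $\theta_k\ge c_0|k|^{-1-\alpha}$ for all $k$.
\end{assumption}

This assumption is in force throughout. The main example is the Kraichnan noise $\theta_k=c_0|k|^{-1-\alpha}$, and $c_0$ may be arbitrarily small. At wave number $|k|$ this noise mixes at rate $|k|^{2-2\alpha}$, while a white noise vorticity acts at rate $|k|$, up to a logarithm. So $\alpha=1/2$ is the critical value for scaling. The covariance of $W$ is
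\begin{equation}\label{eq:Q}
Q(z)=\sum_k\theta_k^2\cos(k\cdot z)\frac{k^\perp\otimes k^\perp}{|k|^2},\qquad Q(0)=2\kappa I_2,\qquad \kappa=\tfrac14\|\theta\|_{\ell^2}^2 .
\end{equation}

\subsection{White noise solutions}

For a trigonometric polynomial $\phi$, let $H_\phi(x,y)=\frac12K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))$. This kernel is bounded and has zero mean in each variable. As in \cite{AC90,Fla18}, the nonlinear term is defined by
\[
\cN_\phi(\omega)=\lim_{N\to\infty}\<\Pi_N\omega\otimes\Pi_N\omega,H_\phi\>\qquad\text{in }L^2(\mu).
\]

\begin{definition}\label{def}
A \emph{white noise solution} of \eqref{eq:SE} consists of independent $(\cF_t)$-Brownian motions $B^k$ and an adapted process $\omega$ with continuous coordinates, such that $\omega_t$ has law $\mu$ for every $t\ge0$ and, for every trigonometric polynomial $\phi$,
\begin{equation}\label{eq:weak}
\d\<\omega_t,\phi\>=\big[\cN_\phi(\omega_t)+\kappa\<\omega_t,\Delta\phi\>\big]\d t+\sum_k\theta_k\<\omega_t,\sigma_k\cdot\nabla\phi\>\,\d B^k_t .
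\end{equation}
The solution is \emph{two-sided} if, for every $t$, the past noise $(B_s)_{s\le t}$ is independent of $(\omega_r,B_r-B_t)_{r\ge t}$.
\end{definition}

Two-sidedness expresses that each realization of the noise preserves $\mu$, so that the state carries no information about the past noise. It is the time reversal of the usual requirement that the future noise be independent of the past. It holds for the standard approximations and passes to limits in law.

Let $\cP$ be the space of polynomials in finitely many $\omega_k$, and let $\p_j=\p/\p\omega_j$. For $\varphi\in\cP$ set
\begin{equation}\label{eq:ops}
X_k\varphi=\sum_j\<\omega,\sigma_k\cdot\nabla e_j\>\p_j\varphi,\qquad
L\varphi=\frac12\sum_k\theta_k^2X_k^2\varphi,\qquad
G\varphi=\sum_j\cN_{e_j}\p_j\varphi .
\end{equation}
The operators $X_k$ are skew-symmetric on $\cP$, so $X_kF$ is defined by duality for $F\in L^2(\mu)$. Let $\cV$ be the Hilbert space of those $F\in L^2(\mu)$ for which
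\[
\cE(F):=\sum_k\theta_k^2\|X_kF\|^2<\infty .
\]
The Fokker--Planck equation of \eqref{eq:SE} is
\begin{equation}\label{eq:FP}
(\rho_t,\varphi)=(\rho_0,\varphi)+\int_0^t\big(\rho_s,(L+G)\varphi\big)\,\d s,\qquad\varphi\in\cP .
\end{equation}
Our first main result is the following.

\begin{theorem}\label{thm:unique}
\begin{itemize}
\item[\rm(1)] There exists a two-sided white noise solution, and the joint law of $(\omega,B)$ is the same for all such solutions.
\item[\rm(2)] This solution is a Markov process. There is $\gamma>0$ such that its semigroup satisfies $\|P_tF-\int F\,\d\mu\|\le\e^{-\gamma t}\|F\|$ for all $F\in L^2(\mu)$.
\item[\rm(3)] For every $\rho_0\in L^2(\mu)$ and $T>0$, the function $\rho_t=P_t^*\rho_0$ is the only solution of \eqref{eq:FP} in $L^\infty(0,T;L^2(\mu))\cap L^2(0,T;\cV)$.
\end{itemize}
\end{theorem}

The class in (3) is that of the gradient estimate under which existence is proved in \cite{FL19b}. Conditioning on $\omega_0$ in (1) gives a global solution from $\mu$-almost every initial vorticity.

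Next we consider three regularizations. In each of them the initial data are independent of the noises.
\begin{itemize}
\item[(G)] \emph{Galerkin approximation, with or without thermal noise.} Let $0\le\nu_N\to0$, let $\tilde B$ be an independent copy of $B$, and let $\omega_0^N=\Pi_N\omega_0$ with $\omega_0$ of law $\mu$. Solve
\[
\d\omega^N+\Pi_N\big(u^N\cdot\nabla\omega^N\d t+\circ\d W\cdot\nabla\omega^N\big)=\nu_N\Delta\omega^N\d t+\sqrt{2\nu_N}\sum_{|k|\le N}|k|e_k\,\d\tilde B^k .
\]
\item[(V)] \emph{Point vortices.} Let $M_N\to\infty$ at any rate. Take independent standard Gaussians $\xi_i$ and independent uniform points $x_0^i$. Set $\omega^N_t=N^{-1/2}\sum_{i\le N}\xi_i(\delta_{x^i_t}-1)$, where
\[
\d x^i=N^{-1/2}\sum_{j\ne i}\xi_jK(x^i-x^j)\,\d t+\sum_{|k|\le M_N}\theta_k\sigma_k(x^i)\circ\d B^k .
\]
\item[(S)] \emph{Smooth noise.} Let $\omega^N$ be any two-sided white noise solution for the coefficients $\theta_k\mathbf 1_{\{|k|\le N\}}$.
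\end{itemize}

\begin{theorem}\label{thm:conv}
In each of the cases {\rm(G)}, {\rm(V)} and {\rm(S)}, the whole sequence $(\omega^N,B)$ converges in law to the solution of Theorem \ref{thm:unique}, for the topology of locally uniform convergence of each coordinate.
\end{theorem}

The proofs use the Wiener chaos decomposition of $L^2(\mu)$. The scheme is that of the graded sector condition \cite{SVY00,HTV12} and of the theory of energy solutions \cite{GJ14,GP20,GPP24}, which was applied to stochastic Navier--Stokes equations in \cite{GT20}. In the SPDEs treated there, the symmetric part of the generator is an explicit Ornstein--Uhlenbeck operator. Equation \eqref{eq:SE} has no viscosity and no additive noise. On the $n$-th chaos, $L$ is the generator of the $n$-point motion of $W$, and it degenerates whenever two points meet. For fixed $n$ this operator was analyzed by Hakulinen \cite{Hak03}. Our key estimate, Proposition \ref{prop:coer}, shows that it controls $1-\alpha$ derivatives in each variable with a loss of only $n^\alpha$. This suffices to dominate the Euler nonlinearity.

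\subsection{Spontaneous stochasticity}

In the linear Kraichnan model, fluid particles split although the velocity field is given \cite{BGK98,LJR02,LJR04}. An analogous effect has been predicted for the velocity field of an inviscid fluid itself: vanishing perturbations at small scales should leave a random limit whose law does not depend on the regularization \cite{Mai16,BMEG24}. Together with Theorem \ref{thm:conv}, the next result proves this for \eqref{eq:SE}.

\begin{theorem}\label{thm:ss}
\begin{itemize}
\item[\rm(1)] Let $\alpha<1/2$. For every white noise solution, two-sided or not, and every $t>0$,
\[
\bE\big\|\bE[\omega_t\,|\,\omega_0,B]\big\|_{H^{-1}}^2<\infty,\qquad\text{whereas}\qquad\|\omega_t\|_{H^{-1}}=\infty\quad\text{a.s.}
\]
Hence the law of $\omega_t$ given $(\omega_0,B)$ is almost surely not a Dirac mass. No white noise solution is a strong solution, and pathwise uniqueness fails.
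\item[\rm(2)] Let $\alpha<(3-\sqrt5)/2\approx0.38$. Let $\omega,\omega'$ be copies of the solution of Theorem \ref{thm:unique} which share $(\omega_0,B)$ and are conditionally independent given $(\omega_0,B)$. There are $C,\delta>0$ such that, for all $t>0$, the law of $(\omega_t,\omega'_t)$ has a density $1+r_t$ with respect to $\mu\otimes\mu$, and
\[
\|r_t\|\le C\exp\big(Ct^{-\delta}-\gamma t\big).
\]
\end{itemize}
\end{theorem}

In case (2) we have $\omega_t\ne\omega_t'$ almost surely, and for $F\in L^2(\mu)$,
\[
\bE\Big|\bE[F(\omega_t)\,|\,\omega_0,B]-\int F\,\d\mu\Big|^2\le\|r_t\|\,\|F\|^2 .
\]
So exact knowledge of the initial datum and of the entire noise path loses its predictive value exponentially fast. By contrast, the approximations (G) with $\nu_N=0$ are functions of $(\omega_0,B)$. By (1), they converge in law but have no subsequence converging in probability.

\begin{remark}
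We do not know whether every white noise solution is two-sided. Our method says nothing about $\alpha>1/2$, and in particular nothing about smooth noise or $W=0$. We do not claim that the range in Theorem \ref{thm:ss}(2) is optimal.
\end{remark}

The paper is organized as follows. Section \ref{sec:prep} describes the generator in terms of Wiener chaos, and Section \ref{sec:est} contains the estimates on the $n$-point motion. We prove Theorem \ref{thm:unique} in Section \ref{sec:uniq}, except for existence, which is obtained in Section \ref{sec:conv} together with Theorem \ref{thm:conv}. The last section is devoted to Theorem \ref{thm:ss}.

\section{Preparations}\label{sec:prep}

We begin with known facts on the nonlinear term, cf.\ \cite{AC90}.

\begin{lemma}\label{lem:N}
For $\phi=\e^{-\i k\cdot x}$ with $k\ne0$, the function $\cN_\phi$ belongs to the second chaos, and
\[
\|\cN_\phi\|\le b_k:=C|k|\log^{1/2}(1+|k|).
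\]
Moreover, for every trigonometric polynomial $\phi$,
\[
\cN_\phi=\lim_{N\to\infty}\sum_{|l|\le N}|l|^{-1}\omega_l\<\omega,\sigma_l\cdot\nabla\phi\>\qquad\text{in }L^2(\mu).
\]
\end{lemma}

\begin{proof}
For $\phi=\e^{-\i k\cdot x}$ we have
\[
\<\Pi_N\omega\otimes\Pi_N\omega,H_\phi\>=\frac12\sum_{j+l=k,\ |j|,|l|\le N}(j^\perp\cdot l)\big(|l|^{-2}-|j|^{-2}\big)\hat\omega_j\hat\omega_l .
\]
The products belong to the second chaos and are orthogonal for distinct pairs $\{j,l\}$. The coefficient is at most $|k|/(|j|\wedge|l|)$, and it is $O(|k|^2|j|^{-2})$ when $|j|\ge2|k|$. This gives the convergence and the bound. By \eqref{eq:sigma}, the sum in the last assertion equals $\<\omega,(K*\Pi_N\omega)\cdot\nabla\phi\>$. For fixed $k$ it differs from the sum above by $O(N)$ orthogonal terms of size $O(N^{-1})$.
\end{proof}

Theorem \ref{thm:ss}(2) involves two solutions driven by the same noise, so we treat $m\in\{1,2\}$ copies at once. \emph{Whenever $m=2$ we assume $\alpha<1/2$.} Definition \ref{def} extends to $\omega=(\omega^1,\dots,\omega^m)$: each $\omega^a$ satisfies \eqref{eq:weak} with the same $B$, and $\omega_t$ has law $\mu^{\otimes m}$. Let $\p_k^a$, $X_k^a$ and $G^a$ act on the variable $\omega^a$. Put $X_k=\sum_aX_k^a$ and $G=\sum_aG^a$, and define $L$, $\cE$ and $\cV$ from $X_k$ as before.

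By \eqref{eq:sigma}, $\|X_k\varphi\|$ and $\|X_k^2\varphi\|$ are bounded uniformly in $k$ for each $\varphi\in\cP$, so $L\varphi\in L^2$. Since $\frac12\sum_k\theta_k^2(\sigma_k\cdot\nabla)^2=\kappa\Delta$, It\^o's formula gives, for any white noise solution,
\begin{equation}\label{eq:ito}
\d\varphi(\omega_t)=(L+G)\varphi(\omega_t)\,\d t+\sum_k\theta_kX_k\varphi(\omega_t)\,\d B^k_t .
\end{equation}

Write $L^2(\mu^{\otimes m})=\bigoplus_n\cC_n$ for the chaos decomposition and $F^{(n)}$ for the components of $F$. The space $\cC_n$ has the orthonormal basis of Hermite products $\Phi_\beta$, where $\beta=(\beta^a_k)$ is a multi-index with $|\beta|=n$. It is isometric to the space of symmetric $L^2$ kernels $f$ on $(\T^2\times\{1,\dots,m\})^n$ which have zero mean in each spatial variable $x_i$. We usually omit the labels $a_i\in\{1,\dots,m\}$. Polynomials correspond to trigonometric polynomials.

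The operator $X_k^a$ is the derivation induced by the skew-symmetric operator $\sigma_k\cdot\nabla$. It therefore preserves $\cC_n$, and on kernels
\begin{equation}\label{eq:kernels}
X_k^af=\sum_{i:\,a_i=a}\sigma_k(x_i)\cdot\nabla_if,\qquad \p^a_kf=\sqrt n\int f(y,a;\cdot)\,e_k(y)\,\d y .
\end{equation}
In particular $\cE(F)=\sum_n\cE(F^{(n)})$. If $F\in\cC_n$ has kernel $f$, then
\[
\cE(F)=\cE_n(f):=\sum_k\theta_k^2\|\Sigma_k\cdot\nabla f\|^2,\qquad\Sigma_k=(\sigma_k(x_1),\dots,\sigma_k(x_n)).
\]
With $\varepsilon(\beta)=\sum_{a,k}|k|^{2-2\alpha}\beta_k^a$, we also have
\begin{equation}\label{eq:eps}
\sum_{i=1}^n\big\||\nabla_i|^{1-\alpha}f\big\|^2=\sum_{a,k}|k|^{2-2\alpha}\|\p_k^aF\|^2=\sum_\beta\varepsilon(\beta)|(F,\Phi_\beta)|^2 .
\end{equation}

\begin{lemma}\label{lem:G}
For $F,\varphi\in\cP$,
\[
\cG(F,\varphi):=(F,G\varphi)=\sum_{a,k}|k|^{-1}\big[(\p_k^aF,X_k^a\varphi)-(X_k^aF,\p_k^a\varphi)\big].
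\]
Thus $\cG$ is antisymmetric, and it vanishes on $\cC_n\times\cC_{n'}$ unless $|n-n'|=1$.
\end{lemma}

\begin{proof}
Norms on a fixed chaos are equivalent, so Lemma \ref{lem:N} gives
\[
G\varphi=\lim_N\sum_a\sum_{|k|\le N}|k|^{-1}\omega_k^aX_k^a\varphi\qquad\text{in }L^2.
\]
By Gaussian integration by parts, $(F,\omega_k^aX_k^a\varphi)=(\p_k^aF,X_k^a\varphi)+(F,\p_k^aX_k^a\varphi)$. The commutator $[\p_k^a,X_k^a]=\sum_j\<e_k,\sigma_k\cdot\nabla e_j\>\p_j^a$ vanishes by \eqref{eq:sigma}. It remains to use the skew-symmetry of $X_k^a$.
\end{proof}

\section{Estimates for the $n$-point motion}\label{sec:est}

We first prove coercivity with an explicit dependence on $n$. We then show that $\cP$ is dense in $\cV$, and that $\cE$ controls $\cG$.

\subsection{Coercivity}

For $x\in(\T^2)^n$ let $d_i=1\wedge\min_{j\ne i}|x_i-x_j|$, with $d_1=1$ if $n=1$. The next lemma says that the noise can move all the points independently, the $i$-th one with diffusivity $d_i^{2\alpha}$. Bounds of this type for kernel matrices go back to \cite{NW91}.

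\begin{lemma}\label{lem:point}
For distinct $x_1,\dots,x_n\in\T^2$ and any $z_1,\dots,z_n\in\R^2$,
\[
S:=\sum_id_i^{2\alpha}|z_i|^2\lesssim\sum_k\theta_k^2\Big|\sum_iz_i\cdot\sigma_k(x_i)\Big|^2 .
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(\{|y|<1/4\})$ equal to $1$ near the origin. The field $V_z(y)=-\nabla^\perp(\chi(y)\,z^\perp\cdot y)$ is divergence free, has zero integral, and satisfies $V_z(0)=z$. Put
\[
v_i(x)=d_i^{2\alpha}V_{z_i}\Big(\frac{x-x_i}{d_i}\Big),\qquad v=\sum_iv_i .
\]
The $v_i$ have disjoint supports, and $\sum_iz_i\cdot v(x_i)=S$. For any $x,y$, at most two of the differences $\nabla v_i(x)-\nabla v_i(y)$ are nonzero. By the Gagliardo characterization of $H^\alpha$ and scaling,
\begin{align*}
\sum_k|k|^{2+2\alpha}\<v,\sigma_k\>^2&\lesssim\iint\frac{|\nabla v(x)-\nabla v(y)|^2}{|x-y|^{2+2\alpha}}\,\d x\,\d y\\
&\le2\sum_i\iint\frac{|\nabla v_i(x)-\nabla v_i(y)|^2}{|x-y|^{2+2\alpha}}\,\d x\,\d y\lesssim S .
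\end{align*}
Expanding $v$ in the basis $(\sigma_k)$ and using the Cauchy--Schwarz inequality, we obtain
\[
S=\sum_k\<v,\sigma_k\>\sum_iz_i\cdot\sigma_k(x_i)\lesssim S^{1/2}\bigg(\sum_k|k|^{-2-2\alpha}\Big|\sum_iz_i\cdot\sigma_k(x_i)\Big|^2\bigg)^{1/2}.
\]
Assumption \ref{ass} completes the proof.
\end{proof}

\begin{lemma}\label{lem:hardy}
Let $A\subset\T^2$ have at most $n$ points, $n\ge1$, and let $d=1\wedge\mathrm{dist}(\cdot,A)$. For smooth $w$ and $g$ on $\T^2$,
\[
\|d^{-\alpha}w\|^2\lesssim n^\alpha\|w\|_{H^\alpha}^2,\qquad\big\||\nabla|^{1-\alpha}g\big\|^2\lesssim n^\alpha\|d^\alpha\nabla g\|^2 .
\]
\end{lemma}

\begin{proof}
The set $\{d<r\}$ has measure $\lesssim nr^2$, so $\|d^{-2\alpha}\|_{L^{1/\alpha,\infty}}\lesssim n^\alpha$. The first bound follows from H\"older's inequality in Lorentz spaces and the embedding $H^\alpha(\T^2)\subset L^{2/(1-\alpha),2}(\T^2)$ of \cite{Pee66}. By duality it gives $\|\nabla g\|^2_{H^{-\alpha}}\lesssim n^\alpha\|d^\alpha\nabla g\|^2$, which is the second bound.
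\end{proof}

\begin{proposition}\label{prop:coer}
For every smooth function $f$ on $(\T^2)^n$,
\begin{equation}\label{eq:coer}
n^{-\alpha}\sum_i\big\||\nabla_i|^{1-\alpha}f\big\|^2\lesssim\sum_i\|d_i^\alpha\nabla_if\|^2\lesssim\cE_n(f).
\end{equation}
Consequently there is $\gamma>0$ such that, for $F\in\cP$,
\begin{equation}\label{eq:gap}
\cE(F)\ge2\gamma\sum_\beta\varepsilon(\beta)^{1-\alpha}|(F,\Phi_\beta)|^2\ge2\gamma\,\big\|F-F^{(0)}\big\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For the first inequality in \eqref{eq:coer}, apply Lemma \ref{lem:hardy} in the variable $x_i$ with the other points fixed. For the second, apply Lemma \ref{lem:point} with $z_i=\nabla_if(x)$ and integrate in $x$. Then \eqref{eq:gap} follows from \eqref{eq:eps}, because $1\le|\beta|\le\varepsilon(\beta)$ for $\beta\ne0$.
\end{proof}

\subsection{Density of polynomials and the sector condition}

The space $\cV$ is defined through weak derivatives, and the fields $\Sigma_k$ are not uniformly Lipschitz. So the next lemma is not a consequence of mollification alone.

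\begin{lemma}\label{lem:dense}
The space $\cP$ is dense in $\cV$. In particular \eqref{eq:gap} holds on $\cV$.
\end{lemma}

\begin{proof}
It suffices to approximate a real $F\in\cV\cap\cC_n$, with kernel $f$. Let $\pi$ be the orthogonal projection onto the symmetric kernels with zero mean in each variable. It commutes with $\Sigma_k\cdot\nabla$. Hence the distributional derivatives $\Sigma_k\cdot\nabla f$ belong to $L^2$, and $\cE_n(f)<\infty$. It is enough to approximate $f$ by arbitrary trigonometric polynomials in the norm $(\|\cdot\|^2+\cE_n)^{1/2}$, and then to apply $\pi$.

Each $\Sigma_k$ is a smooth vector field, so the chain rule holds for $\Sigma_k\cdot\nabla$ by Friedrichs' commutator lemma. By dominated convergence, $M\tanh(f/M)\to f$ in the above norm as $M\to\infty$. We may thus assume that $f$ is bounded.

Let $\zeta$ be a smooth function on $\R^2$ with values in $[0,1]$, equal to $0$ near the origin and to $1$ outside the unit ball. Set $\eta_r=\prod_{i<j}\zeta((x_i-x_j)/r)$. Since $|\sigma_k(x)-\sigma_k(y)|\lesssim1\wedge(|k||x-y|)$,
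\[
\cE_n(\eta_r)\lesssim_n\sum_k\theta_k^2\,r^{-2}\big(1\wedge r^2|k|^2\big)\,r^2\longrightarrow0\qquad(r\to0).
\]
By the product rule, $\eta_rf\to f$ in the above norm.

By Lemma \ref{lem:point}, the vectors $\Sigma_k(x)$ span $\R^{2n}$ at every configuration $x$ of distinct points. Near such a configuration, $2n$ of them form a smooth frame, so $f$ is locally in $H^1$ there. Hence $\eta_rf\in H^1((\T^2)^n)$. Finally, trigonometric polynomials are dense in $H^1$, and $\cE_n(g)\lesssim_n\|\nabla g\|^2$.
\end{proof}

\begin{proposition}\label{prop:sector}
For $F\in\cP\cap\cC_{n+1}$ and $\varphi\in\cP\cap\cC_n$,
\begin{equation}\label{eq:sector}
|\cG(F,\varphi)|\lesssim(n+1)\,\cE(F)^{1/2}\cE(\varphi)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
For these degrees only the first term in Lemma \ref{lem:G} is present.

Let $m=1$. We have $|k|^{-1}\le c_0^{-1}|k|^\alpha\theta_k$ and $2\alpha\le2-2\alpha$. Hence \eqref{eq:eps} and \eqref{eq:coer} give
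\[
|\cG(F,\varphi)|\lesssim\Big(\sum_k|k|^{2\alpha}\|\p_kF\|^2\Big)^{1/2}\cE(\varphi)^{1/2}\lesssim(n+1)^{\alpha/2}\cE(F)^{1/2}\cE(\varphi)^{1/2}.
\]

Let $m=2$, so that $\alpha<1/2$. Now $\cE$ does not control $X_k^a$ directly, and we argue with the kernels $f$ and $g$ of $F$ and $\varphi$. By \eqref{eq:sigma} and \eqref{eq:kernels},
\[
\cG(F,\varphi)=\sqrt{n+1}\sum_{i=1}^n\int w_i\cdot\nabla_ig,\qquad w_i(x)=\int K(x_i-y)f(y,a_i;x)\,\d y,
\]
where the first integral includes the sum over labels. Fix all variables except $y$ and $x_i$, and write $\hat f(k,j)$ for the Fourier coefficients in these two. The $l$-th Fourier coefficient of $w_i$ in $x_i$ has modulus at most $\sum_{k\ne0}|k|^{-1}|\hat f(k,l-k)|$. Moreover,
\[
\sum_{k\ne0}|k|^{-2}\big(|k|+|l-k|\big)^{-2+2\alpha}\lesssim(1+|l|)^{-2+2\alpha}\log(2+|l|)\lesssim(1+|l|)^{-2\alpha}.
\]
By the Cauchy--Schwarz inequality, the symmetry of $f$ and \eqref{eq:coer},
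\[
\|w_i\|^2_{L^2H^\alpha_{x_i}}\lesssim\big\||\nabla_y|^{1-\alpha}f\big\|^2+\big\||\nabla_i|^{1-\alpha}f\big\|^2\lesssim(n+1)^{\alpha-1}\cE(F).
\]
Lemma \ref{lem:hardy} then yields $\sum_i\|d_i^{-\alpha}w_i\|^2\lesssim(n+1)^{2\alpha}\cE(F)$. Also $\sum_i\|d_i^\alpha\nabla_ig\|^2\lesssim\cE(\varphi)$ by \eqref{eq:coer}. This proves \eqref{eq:sector} with the constant $(n+1)^{1/2+\alpha}$.
\end{proof}

Let $\cV_n=\cV\cap\bigoplus_{j\le n}\cC_j$. By Lemma \ref{lem:dense} and antisymmetry, $\cG$ extends continuously to $\cV\times\cV_n$ for each $n$, and \eqref{eq:sector} remains valid. For $F\in\cV$ and $\varphi\in\cP$ we have
\begin{equation}\label{eq:form}
\big(F,(L+G)\varphi\big)=-\tfrac12\cE(F,\varphi)+\cG(F,\varphi),
\end{equation}
where $\cE(\cdot,\cdot)$ is the bilinear form of $\cE$.

\section{Uniqueness in law}\label{sec:uniq}

To identify the joint law of $(\omega,B)$ we need a tilted form of \eqref{eq:FP}. For a finitely supported real sequence $h=(h_k)$, let $Y_h=\sum_kh_k\theta_kX_k$ and consider
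\begin{equation}\label{eq:FPh}
(\rho_t,\varphi)=(\rho_0,\varphi)+\int_0^t\big(\rho_s,(L+G+\i Y_h)\varphi\big)\,\d s,\qquad\varphi\in\cP .
\end{equation}
A complex-valued solution has \emph{finite energy} if it belongs to $L^\infty(0,T;L^2)\cap L^2(0,T;\cV)$ for every $T$ under consideration.

\subsection{The Fokker--Planck equation}

\begin{proposition}\label{prop:FP}
Every finite energy solution of \eqref{eq:FPh} satisfies $\|\rho_t\|\le\e^{|h|^2t/2}\|\rho_0\|$, and is therefore determined by $\rho_0$. If $h=0$, then
\begin{equation}\label{eq:energy}
\|\rho_t\|^2+\int_0^t\cE(\rho_s)\,\d s=\|\rho_0\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho^{\le n}=\sum_{j\le n}\rho^{(j)}$. By \eqref{eq:form} and Lemma \ref{lem:dense}, equation \eqref{eq:FPh} extends to $\varphi\in\cV_n$. Thus $\rho^{\le n}\in L^2(0,T;\cV_n)\cap H^1(0,T;\cV_n^*)$, and the Lions--Magenes lemma allows us to test with its complex conjugate. By antisymmetry, $\cG(\rho^{\le n},\bar\rho^{\le n})$ is purely imaginary. We obtain
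\[
\|\rho_t^{\le n}\|^2+\int_0^t\cE(\rho_s^{\le n})\,\d s=\|\rho_0^{\le n}\|^2+2\,\mathrm{Re}\int_0^t\Big[\i\big(\rho_s^{\le n},Y_h\bar\rho_s^{\le n}\big)+\cG\big(\rho_s^{(n+1)},\bar\rho_s^{(n)}\big)\Big]\d s .
\]
The numbers $E_n=\int_0^T\cE(\rho_s^{(n)})\,\d s$ are summable, so $\liminf_n(n+1)(E_n+E_{n+1})=0$. By \eqref{eq:sector}, the term with $\cG$ tends to zero along a subsequence. This proves \eqref{eq:energy} when $h=0$. In general we use $2|(F,Y_h\bar F)|\le\cE(F)+|h|^2\|F\|^2$ and Gronwall's inequality.
\end{proof}

\subsection{Densities of two-sided solutions}

The next result is the only place where the uniqueness proof uses two-sidedness. It is a version of the forward--backward martingale argument of Lyons and Zheng \cite{LZ88}.

\begin{proposition}\label{prop:density}
Let $(\omega,B)$ be a two-sided white noise solution with $m\in\{1,2\}$. Let $s\ge0$, $Z\in L^2(\cF_s)$, and
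\[
M_t=\exp\Big(\i h\cdot(B_t-B_s)+\tfrac12|h|^2(t-s)\Big),\qquad t\ge s .
\]
Define $\rho_t\in L^2(\mu^{\otimes m})$ by $(\rho_t,F)=\bE[ZM_tF(\omega_t)]$. Then $(\rho_{s+t})_{t\ge0}$ is a finite energy solution of \eqref{eq:FPh}.
\end{proposition}

\begin{proof}
Shifting time, we may take $s=0$. Since $\omega_t$ has law $\mu^{\otimes m}$, the function $\rho_t$ is well defined, and $\|\rho_t\|\le\e^{|h|^2t/2}\|Z\|$. Equation \eqref{eq:FPh} follows from \eqref{eq:ito} and $\d M=\i M\,h\cdot\d B$.

Fix $T>0$ and finitely many step functions $\Psi_k:[0,T]\to\cP$. Put $|\!|\!|\Psi|\!|\!|^2=\int_0^T\sum_k\|\Psi_k(t)\|^2\d t$. Take a partition $(t_j)$ containing the jump times. Let $\Psi_{k,j}$ be the value of $\Psi_k$ on $(t_j,t_{j+1})$, let $\Delta_jB=B_{t_{j+1}}-B_{t_j}$, and set
\[
S^-=\sum_{k,j}M_{t_j}\Psi_{k,j}(\omega_{t_j})\,\Delta_jB^k,\qquad S^+=\sum_{k,j}M_{t_{j+1}}\Psi_{k,j}(\omega_{t_{j+1}})\,\Delta_jB^k .
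\]
The difference is a sum of discrete covariations. By \eqref{eq:ito}, as the mesh tends to zero,
\begin{equation}\label{eq:cov}
S^+-S^-\longrightarrow\int_0^T\sum_kM_t\big(\theta_kX_k\Psi_k(t)+\i h_k\Psi_k(t)\big)(\omega_t)\,\d t\quad\text{in probability.}
\end{equation}

The terms of $S^-$ are orthogonal, so $\|S^-\|\le\e^{|h|^2T/2}|\!|\!|\Psi|\!|\!|$. The terms of $S^+/M_T$ are orthogonal as well. Indeed, $M_t/M_T$ depends only on the increments of $B$ after time $t$. By two-sidedness, $\Delta_jB$ is therefore independent of its own coefficients together with all the terms of index larger than $j$. As $|M_t/M_T|\le1$, the sum $S^+$ obeys the same bound as $S^-$.

By Fatou's lemma, the limit in \eqref{eq:cov} has $L^2$ norm at most $2\e^{|h|^2T/2}|\!|\!|\Psi|\!|\!|$. The part containing $h_k$ has norm at most $C_{h,T}|\!|\!|\Psi|\!|\!|$. Multiplying by $Z$ and taking expectations, we find
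\[
\bigg|\int_0^T\sum_k\theta_k\big(\rho_t,X_k\Psi_k(t)\big)\,\d t\bigg|\le C_{h,T}\|Z\|\,|\!|\!|\Psi|\!|\!| .
\]
By the Riesz representation theorem, $\rho\in L^2(0,T;\cV)$.
\end{proof}

\subsection{Proof for Theorem \ref{thm:unique}}

Existence is proved in Section \ref{sec:conv}, so let $(\omega,B)$ be a two-sided solution. Given $\rho_0\in L^2(\mu)$, Proposition \ref{prop:density} with $Z=\rho_0(\omega_0)$ provides a finite energy solution of \eqref{eq:FPh}. It is unique by Proposition \ref{prop:FP}, and we denote it by $R^h_t\rho_0$. The operators $R_t^h$ do not depend on the choice of $(\omega,B)$.

Let $0=t_0<\dots<t_r$, let $F_0,\dots,F_r$ be bounded, and let $h^1,\dots,h^r$ be finitely supported. Set
\[
Z_r=F_0(\omega_0)\prod_{j=1}^rF_j(\omega_{t_j})\,\e^{\i h^j\cdot(B_{t_j}-B_{t_{j-1}})},
\]
and define $\varrho_r$ by $(\varrho_r,F)=\bE[Z_rF(\omega_{t_r})]$. Then $\varrho_0=F_0$. By Proposition \ref{prop:density},
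\[
\varrho_r=\e^{-|h^r|^2\tau/2}\,F_r\,R^{h^r}_{\tau}\varrho_{r-1},\qquad\tau=t_r-t_{r-1}.
\]
Hence $\bE Z_r=(\varrho_r,1)$ is the same for all two-sided solutions. This determines the law of $(\omega,B)$ and proves (1).

Let $P_t=(R_t^0)^*$. For $Z\in L^2(\cF_s)$ and $h=0$, the same propositions give
\[
\bE[ZF(\omega_{s+t})]=\bE[Z\,P_tF(\omega_s)].
\]
This is the Markov property, and (3) follows too. The mean of $\rho_t$ is conserved. If it is zero, \eqref{eq:energy} and \eqref{eq:gap} give $\|\rho_t\|\le\e^{-\gamma t}\|\rho_0\|$. This proves (2) by duality. \qed

\section{Existence and convergence of approximations}\label{sec:conv}

We show that the approximations are tight and that every limit point is a two-sided white noise solution. Case (G) then gives existence, and uniqueness in law gives Theorem \ref{thm:conv}. The compactness argument follows \cite{Fla18,FL19a}.

\begin{proof}[Proof of Theorem \ref{thm:conv}]
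\emph{Step 1: Invariance and independence.} In case (G), the transport and Euler vector fields on the range of $\Pi_N$ are divergence free and tangent to spheres. The remaining terms form an Ornstein--Uhlenbeck process with invariant law $\mu_N=(\Pi_N)_\#\mu$. So the SDE is globally well posed and preserves $\mu_N$. This remains true if we add a bounded deterministic drift to $B$. By Girsanov's theorem and the totality of exponential martingales, $\omega^N_t$ is independent of $(B_s)_{s\le t}$.

In case (V), the vortices almost surely never collide \cite{FL19a}. If $K$ is mollified near the origin, the stochastic flow preserves Lebesgue measure for almost every path of $B$. It agrees with the true dynamics until two vortices come close. Hence, given $B$ and $(\xi_i)$, the points $x^i_t$ are independent and uniform.

In both cases the future is a function of the present state and of the later increments of the noises. So in all three cases $(\omega^N,B)$ has the independence property in Definition \ref{def}, and the increments of $B$ after time $t$ are independent of the past of $(\omega^N,B)$. The law of $\omega^N_t$ does not depend on $t$, and it converges to $\mu$; in case (V) this is the central limit theorem. Moreover $\bE\<\omega^N_t,\psi\>^4\lesssim\|\psi\|_\infty^4$.

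\smallskip
\emph{Step 2: The equation.} Fix a real trigonometric polynomial $\phi$. For large $N$,
\begin{equation}\label{eq:approx}
\d\<\omega^N_t,\phi\>=b^N_t\,\d t+\sum_k\theta_k^N\<\omega_t^N,\sigma_k\cdot\nabla\phi\>\,\d B^k_t+\d\mathfrak m^N_t .
\end{equation}
Here $0\le\theta_k^N\le\theta_k$ and $\theta_k^N\to\theta_k$. The martingale $\mathfrak m^N$ is present only in case (G), where it has quadratic variation $2\nu_N\|\nabla\phi\|^2t$. The law of the drift $b_t^N$ does not depend on $t$. With
\[
p_M(\omega)=\<\Pi_M\omega\otimes\Pi_M\omega,H_\phi\>+\kappa\<\omega,\Delta\phi\>,
\]
we claim that
\begin{equation}\label{eq:drift}
\lim_{M\to\infty}\limsup_{N\to\infty}\bE\big|b^N_t-p_M(\omega_t^N)\big|^2=0 .
\end{equation}

The linear part of $b^N$ is $\<\omega^N,\phi_N\>$ for some $\phi_N\to\kappa\Delta\phi$ in $L^2$. This is clear in cases (V) and (S). In case (G),
\[
\phi_N=\nu_N\Delta\phi+\frac12\sum_k\theta_k^2\,\sigma_k\cdot\nabla\Pi_N(\sigma_k\cdot\nabla\phi).
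\]
Since $\sigma_k$ is orthogonal to $k$, the functions $\sigma_k\cdot\nabla\Pi_N(\sigma_k\cdot\nabla\phi)$ are bounded uniformly in $k$ and $N$. So dominated convergence applies.

For the quadratic part, Lemma \ref{lem:N} covers (G) and (S). In case (V) this part is $N^{-1}\sum_{i\ne j}\xi_i\xi_jH_\phi(x^i,x^j)$. Let $H^M=(\Pi_M\otimes\Pi_M)H_\phi$. The difference from the quadratic part of $p_M$ is
\[
\frac1N\sum_{i\ne j}\xi_i\xi_j(H_\phi-H^M)(x^i,x^j)-\frac1N\sum_i\xi_i^2H^M(x^i,x^i).
\]
The first sum has second moment at most $2\|H_\phi-H^M\|^2$. The second tends to zero in $L^2$ as $N\to\infty$, because $\int H^M(x,x)\,\d x=0$. This proves \eqref{eq:drift}.

\smallskip
\emph{Step 3: Passage to the limit.} The drifts in \eqref{eq:approx} are bounded in $L^2$. By Step 1 and the Burkholder--Davis--Gundy inequality, the increments of the martingales over $[s,t]$ have fourth moments $O(|t-s|^2)$. Hence each coordinate is tight in $C([0,T])$, and the sequence $(\omega^N,B)$ is tight in the product topology.

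Let $(\omega,B)$ be a limit point, with its natural filtration. The one-time law is $\mu$, and both independence properties pass to the limit. In \eqref{eq:approx} we may replace $b^N$ by $p_M(\omega^N)$, drop $\mathfrak m^N$, keep finitely many $k$, and replace the stochastic integrals by Riemann sums. By \eqref{eq:drift}, $\theta\in\ell^2$ and the bounds on increments, the resulting error is arbitrarily small in $L^2$, uniformly for large $N$. The same holds for the terms of \eqref{eq:weak} evaluated at the limit. What remains is a continuous functional of the paths, so $(\omega,B)$ satisfies \eqref{eq:weak}.
\end{proof}

\section{Spontaneous stochasticity}

\subsection{Proof for Theorem \ref{thm:ss}(1)}

The second moments $\bE|\hat\omega_k(t)|^2$ are identically $1$. We show that those of the conditional mean are dominated by the \emph{minimal} solution of a linear system, which decays in $k$. The use of Wiener chaos in $B$ comes from \cite{LJR02}, and the $\ell^p$ estimate is adapted from \cite{LTZ24,Row25}.

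\smallskip
\emph{Step 1: Comparison.} Let $J_r$ be the orthogonal projection onto the closed span of the products $F(\omega_0)I$, where $I$ is a multiple Wiener integral of $B$ of order at most $r$. Put $J_{-1}=0$. Then $J_r\to\bE[\,\cdot\,|\,\omega_0,B]$ strongly. For adapted square integrable $\eta$, the process $J_r\eta$ is adapted, and It\^o's isometry gives
\[
J_r\int_0^t\eta\,\d B^l=\int_0^tJ_{r-1}\eta\,\d B^l .
\]
Apply $J_r$ to \eqref{eq:weak} with $\phi=\e^{-\i k\cdot x}$, and let $C_k^r(t)=\bE|J_r\hat\omega_k(t)|^2\le1$. It\^o's formula and Lemma \ref{lem:N} give
\[
\frac{\d}{\d t}C_k^r\le-2\kappa|k|^2C_k^r+\sum_{j\ne k}q(k,j)C_j^{r-1}+2b_k,\qquad q(k,j)=\theta_{k-j}^2\frac{(k^\perp\cdot j)^2}{|k-j|^2}.
\]
The rates $q$ are symmetric, and $\sum_jq(k,j)=2\kappa|k|^2$ by \eqref{eq:Q}.

For $R>0$ let $Y^R$ solve the finite linear system
\begin{equation}\label{eq:Y}
\frac{\d}{\d t}Y_k=\sum_jq(k,j)(Y_j-Y_k)+2b_k,\qquad Y_k(0)=1\qquad(0<|k|\le R),
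\end{equation}
with $Y_j=0$ for all other $j$. It is nonnegative, even in $k$, and increasing in $R$. By monotone convergence, $Y^\infty=\sup_RY^R$ satisfies the Duhamel form of \eqref{eq:Y} for all $k\ne0$. Induction on $r$ gives $C^r\le Y^\infty$. Therefore
\begin{equation}\label{eq:compare}
\bE\big|\bE[\hat\omega_k(t)\,|\,\omega_0,B]\big|^2\le Y_k^\infty(t).
\end{equation}

\emph{Step 2: An $\ell^p$ bound.} Let $z$ be a real, even, finitely supported sequence, and let $f(x,y)=\sum_kz_k\e^{\i k\cdot(x-y)}=:g(x-y)$. By \eqref{eq:Q} and Parseval's identity,
\[
\cE_2(f)=2\int\big(Q(0)-Q\big):\nabla g\otimes\nabla g=\sum_{k,j}q(k,j)(z_k-z_j)^2 .
\]
By \eqref{eq:coer}, this is $\gtrsim\sum_k|k|^{2-2\alpha}z_k^2$.

Fix $p\ge2$ with $p(1-2\alpha)>4-2\alpha$, and put $D(Y)=\sum_k|k|^{2-2\alpha}Y_k^p$. For $a,b\ge0$ we have
\[
(a-b)(a^{p-1}-b^{p-1})\ge\frac{4(p-1)}{p^2}\big(a^{p/2}-b^{p/2}\big)^2 .
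\]
Taking $z=Y^{p/2}$, we obtain $c>0$ such that
\[
p\sum_kY_k^{p-1}\sum_jq(k,j)(Y_j-Y_k)\le-c\,D(Y)
\]
for all nonnegative, even, finitely supported $Y$.

Write $Y^R=Y'+Y''$, where $Y'$ solves \eqref{eq:Y} without the source and $Y''$ solves it with zero initial datum. By Young's inequality,
\[
\frac{\d}{\d t}\|Y''\|_{\ell^p}^p\le-\frac c2D(Y'')+C\sum_k|k|^{2-2\alpha}\big(b_k|k|^{2\alpha-2}\big)^p .
\]
The last series converges by the choice of $p$. So $\|Y''\|_{\ell^p}$ is bounded uniformly in $t$ and $R$.

Next, $0\le Y'\le1$ by the maximum principle. Hence $y=\|Y'\|_{\ell^p}^p$ satisfies $y\le C\lambda^2+\lambda^{2\alpha-2}D(Y')$ for every $\lambda>0$. Optimizing in $\lambda$ gives $D(Y')\gtrsim y^{2-\alpha}$. Since $\dot y\le-cD(Y')$, it follows that $y(t)\lesssim t^{-1/(1-\alpha)}$, uniformly in $R$. Thus $Y^\infty(t)\in\ell^p$ for $t>0$.

\smallskip
\emph{Step 3: Conclusion.} The sequence $|k|^{-2}$ belongs to $\ell^{p/(p-1)}$. So \eqref{eq:compare} and H\"older's inequality give the first assertion. On the other hand, $\sum_k|k|^{-2}\omega_k^2=\infty$ for $\mu$-almost every $\omega$. Hence $\omega_t\ne\bE[\omega_t\,|\,\omega_0,B]$ almost surely, and the conditional law is almost surely not a Dirac mass. As in the Yamada--Watanabe construction, two copies which are conditionally independent given $(\omega_0,B)$ are solutions for a common filtration. They differ with positive probability, so pathwise uniqueness fails. \qed

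\subsection{Proof for Theorem \ref{thm:ss}(2)}

The pair $(\omega,\omega')$ starts on the diagonal, so its initial law has no density. We approximate that law by kernels of finite rank, and bound their evolution by an argument of Nash type.

\smallskip
\emph{Step 1: Two copies with independent data.} Let $\omega^1,\omega^2$ be copies of the solution which are conditionally independent given $B$ alone. By the two independence properties of $(\omega,B)$:
\begin{itemize}
\item $\omega_t$ is independent of $B$;
\item the conditional law of $(\omega_s)_{s\le t}$ given $B$ depends only on $(B_s)_{s\le t}$;
\item the conditional law of $(\omega_r)_{r\ge t}$ given $B$ depends only on $(B_r-B_t)_{r\ge t}$.
\end{itemize}
These properties pass to the pair. So $(\omega^1,\omega^2)$ is a two-sided white noise solution with $m=2$.

From now on $\beta,\beta'$ are multi-indices for a single copy. For a finite set $A$ of nonzero multi-indices, let $\rho^A$ be given by Proposition \ref{prop:density} with $s=0$, $h=0$ and
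\[
Z=\sum_{\beta\in A}\Phi_\beta(\omega_0^1)\Phi_\beta(\omega_0^2).
\]
It has zero mean and satisfies \eqref{eq:energy}.

Fix $t>0$ and write $\bE[F(\omega_t)\,|\,\omega_0,B]=(U^BF)(\omega_0)$. Since $\omega_0$ is independent of $B$, we have $\bE\|U^BF\|^2\le\|F\|^2$. By conditional independence,
\begin{equation}\label{eq:rhoA}
(\rho_t^A,F\otimes F')=\bE\sum_{\beta\in A}(\Phi_\beta,U^BF)(\Phi_\beta,U^BF').
\end{equation}
By Bessel's inequality, $\rho^A_t$ is the kernel of an operator of norm at most $1$ on $L^2(\mu)$. Its coefficients $\rho_{\beta\beta'}=(\rho_t^A,\Phi_\beta\otimes\Phi_{\beta'})$ therefore satisfy
\begin{equation}\label{eq:row}
\sum_{\beta'}\rho_{\beta\beta'}^2\le1\qquad\text{for every }\beta .
\end{equation}

\emph{Step 2: A Nash inequality.} For $\tau>0$,
\[
\log\sum_\beta\e^{-\tau\varepsilon(\beta)}=\sum_{j\ge1}\frac1j\sum_{k\ne0}\e^{-j\tau|k|^{2-2\alpha}}\lesssim\tau^{-1/(1-\alpha)} .
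\]
Taking $\tau=\Lambda^{-(1-\alpha)/(2-\alpha)}$ shows that at most $\exp(C_1\Lambda^{1/(2-\alpha)})$ multi-indices have $\varepsilon(\beta)\le\Lambda$. Let $y(t)=\|\rho_t^A\|^2$. We use \eqref{eq:row} for these $\beta$, and \eqref{eq:gap} for the others. This gives
\[
y\le\exp\big(C_1\Lambda^{1/(2-\alpha)}\big)+(2\gamma)^{-1}\Lambda^{\alpha-1}\cE(\rho_t^A),\qquad\Lambda>0 .
\]
When $y>2$, choose $\Lambda$ so that the first term equals $y/2$. By \eqref{eq:energy},
\[
\dot y=-\cE(\rho_t^A)\le-c\,y\,\big(\log(y/2)\big)^{(1-\alpha)(2-\alpha)} .
\]
The exponent exceeds $1$ exactly when $\alpha<(3-\sqrt5)/2$. Write it as $1+1/\delta$. Since $y$ is nonincreasing, integration gives $y(t)\le2\exp(Ct^{-\delta})$, whatever the value of $y(0)$. Also $\dot y\le-2\gamma y$ by \eqref{eq:gap}. Combining the two bounds, we obtain
\[
\|\rho_t^A\|\le C\exp\big(Ct^{-\delta}-\gamma t\big),\qquad\text{uniformly in }A .
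\]

\emph{Step 3: Conclusion.} Let $A$ increase to the set of all nonzero multi-indices, and let $r_t$ be a weak limit point of $\rho_t^A$ in $L^2(\mu\otimes\mu)$. It satisfies the same bound. Since $\omega_t$ is independent of $B$, we have $(1,U^BF)=\int F\,\d\mu$. So \eqref{eq:rhoA} and Parseval's identity give
\[
(1+r_t,F\otimes F')=\bE\,(U^BF,U^BF')=\bE\big[F(\omega_t)F'(\omega_t')\big].
\]
Hence $1+r_t$ is the density of the law of $(\omega_t,\omega_t')$. \qed

\end{document}
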